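\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{maincons}{Main Construction}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\KO}{\mathit{KO}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bSO}{\mathbf{SO}}
\newcommand{\bSF}{\mathbf{SF}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Symmetries of exotic spheres]{On the symmetries of exotic spheres\\ and the element $\beta_1$}
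\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exotic spheres that bound parallelizable manifolds can have large symmetry groups. We show that the same is true of those that do not: every compact Lie group acts smoothly and effectively on an exotic sphere of even dimension. For infinitely many even $n$ we construct an exotic $n$-sphere with an effective action of a compact connected group whose dimension is asymptotic to $(n/2)^{3/4}$ and whose rank is asymptotic to $(n/2)^{1/2}$. These spheres represent powers of $\beta_1$. We then bound the rank of a torus acting on a homotopy sphere in terms of the Adams--Novikov filtration. The bound shows that the rank in our examples is optimal up to a logarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}
Exotic spheres are less symmetric than the round sphere. The degree of symmetry $N(\Sigma)$ is the largest dimension of a compact Lie group that acts smoothly and effectively on $\Sigma$. W.-Y.~Hsiang \cite{hsiang} proved $N(\Sigma)<n^2/8+1$ for exotic spheres of dimension $n\ge 40$, and the Brieskorn equations show that quadratic growth occurs. All Brieskorn spheres, however, bound parallelizable manifolds. The remaining exotic spheres are called \emph{very exotic}. They are those with nonzero Pontryagin--Thom invariant
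\begin{gather*}
 [\Sigma]\in\coker\bigl(J:\pi_n(\mathrm{SO})\to\pi_n^s\bigr),
\end{gather*}
and they include all exotic spheres of even dimension $n\ge 6$ (see \cite{km}).

Upper bounds for the symmetry of very exotic spheres were obtained by the Hsiangs \cite{hh}, by Lawson and Yau \cite{ly}, and by Schultz, who reached a bound linear in $n$ (see \cite{schultz71}, \cite{schultz85}). The existence results concern small groups, mostly $\Sph^1$ and $\Sph^3$ (see \cite{bredon67}, \cite{schultz73}, \cite{botq}, \cite{bauq}). Botvinnik and Quigley \cite{botq} relate actions of larger tori to iterated Mahowald invariants. We know of no earlier family of very exotic spheres whose degree of symmetry was shown to be unbounded.

P\"uttmann \cite{puttmann} turned a concrete presentation of the group $\pi_6(\Sph^3)$ into exotic actions of $\Sph^3$. The odd part of that group is generated by the element $\alpha_1$. We obtain actions of arbitrarily large groups from a presentation of the element $\beta_1$, the first odd primary class outside the image of $J$. For an odd prime $p$ put $k=p(p-1)$ and $b=2k-2$. The $p$-component of $\pi_b^s$ has order $p$, and $\beta_1$ is a generator \cite{toda}.

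\begin{maincons}
Let $G=\U(r_1)\times\dots\times\U(r_l)$ with $0<r_i<p$, let $r=\sum r_i$, and let $y\in\pi_d^s$ with $d>2r$. We construct a smooth effective action of $G$ on a homotopy sphere $\Sigma$ of dimension $d+rb$ with $[\Sigma]=\beta_1^r\,y$.
\end{maincons}

Hopkins and Miller proved that $\beta_1^j\ne0$ for $j\le(p-1)^2$. More precisely, $\beta_1^j$ is detected in filtration $2j$ in the homotopy fixed point spectral sequence of their higher real $K$-theory (see \cite[Section 2]{nave}). Its Adams--Novikov filtration is therefore $2j$. The image of $J$ has no odd torsion in even degrees, so $\beta_1^j$ is nonzero in $\coker J$. Now let $y=\beta_1$ and $G=\U(p-1)^{p-2}$, and call the resulting sphere $\Sigma_p$. Here $r=(p-1)(p-2)$, so that $b>2r$ and $r+1\le(p-1)^2$.

\begin{thm}\label{large}
For every odd prime $p$ the group $G=\U(p-1)^{p-2}$ acts smoothly and effectively on a very exotic sphere $\Sigma_p$ of the even dimension
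\begin{gather*}
 n=2(p^2-3p+3)(p^2-p-1).
\end{gather*}
As $p\to\infty$ we have $\dim G\sim(n/2)^{3/4}$ and $\rk G\sim(n/2)^{1/2}$.
\end{thm}

A compact Lie group embeds in $\U(p-1)$ for all large $p$.

\begin{cor}
Every compact Lie group acts smoothly and effectively on exotic spheres of infinitely many even dimensions.
\end{cor}

Each circle factor in the construction raises the Adams--Novikov filtration. Our second result says that high filtration is necessary for any action of large rank. It is an analogue of Knapp's theorem \cite{knapp} that the filtration of an invariantly framed Lie group is at least its rank.

\begin{thm}\label{estimate}
Suppose that a torus of rank at least $3+(4m+5)\lceil\log_2n\rceil$ acts smoothly and effectively on a homotopy sphere $\Sigma$ of dimension $n\ge5$. Then $\Sigma$ has a stable framing whose bordism class has Adams--Novikov filtration at least $m$.
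\end{thm}

For every framing of $\Sigma_p$ the $p$-component of the bordism class is $\beta_1^{r+1}$. We can thus apply the theorem with $m=2r+3$.

\begin{cor}
Let $r=(p-1)(p-2)$ and $n=\dim\Sigma_p$. The largest rank of a torus that acts smoothly and effectively on $\Sigma_p$ lies between $r$ and $2+(8r+17)\lceil\log_2n\rceil$. In particular, it is $n^{1/2+o(1)}$.
\end{cor}

\begin{rem}
Hopkins and Smith conjectured that the largest filtration of a nonzero class in the first $n$ stems is $n^{1/2+o(1)}$ (see \cite[Conjecture 2.2]{burklund}). If this bound holds uniformly in the prime, then by Theorem~\ref{estimate} the exponent $1/2$ of Theorem~\ref{large} is optimal among all very exotic spheres. We do not decide whether the exponent $3/4$ can be raised, and we do not obtain unbounded symmetry at a single prime.
\end{rem}

\section{Outline of the construction and of the estimate}
Our actions are linear near all orbits that are not free. We begin with the one-point compactification $\Sph^V$ of the representation
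\begin{gather*}
 V=\R^{d-2r}\oplus M,\qquad M=\{\text{complex $r\times k$ matrices}\},
\end{gather*}
where $G\subset\U(r)$ multiplies from the left. We change the smooth structure on the space of free orbits and pull the principal bundle back. The idea of producing actions by such a change is present in Bredon's pairing \cite{bredon67}. The task is to find a change that is still visible on the sphere.

This task is solved in two steps. First, $\beta_1$ factors through the Hopf fibration $\Sph^{2k-1}\to\CP^{k-1}$. Using this for each row of a matrix, we factor $\beta_1^r$ through the orbit space of the maximal torus $T$. Second, the matrices with orthogonal rows are the zeros of a family of vector fields on $G/T$. Restricting to these matrices moves the class into the free $G$-orbits and multiplies it by the Euler characteristic of $G/T$, as for the transfer of Becker and Gottlieb \cite{bg}. This number is prime to $p$ because $r_i<p$.

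\smallskip

For Theorem~\ref{estimate} we compare the given action with its tangent representation $V$ at a fixed point. The comparison map has an equivariant normal invariant, a tool used throughout Schultz's work \cite{schultz85}. The essential feature of a smooth action is that this invariant involves only the weights of $V$. After passing to a subtorus, every small set of weights can be enlarged by a weight that creates no new linear relations. The spectral sequence of the filtration by orbit dimension then vanishes in its first columns. We use this twice: to frame the sphere along the small orbits, and to push the resulting cohomotopy class into high filtration.

\smallskip

Section~\ref{beta} contains the presentation of $\beta_1$, and section~\ref{unitary} completes the Main Construction. The remaining sections are independent of these two. Section~\ref{flats} treats the combinatorics of the weights, section~\ref{orbits} the orbit filtration, and section~\ref{proofest} the proof of Theorem~\ref{estimate}.

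\section{The element $\beta_1$ via the Hopf fibration}\label{beta}
The next lemma is a form of Toda's description of $\beta_1$ as a $p$-fold bracket of $\alpha_1$.

\begin{lem}\label{hopf}
There is a stable map $\CP^{k-1}\to\Sph^1$ whose composition with the Hopf fibration $\Sph^{2k-1}\to\CP^{k-1}$ is $\beta_1$.
\end{lem}

\begin{proof}
Put $q=2(p-1)$ and localize at $p$. Stably, $\CP^k$ splits into summands according to the dimension of the cells modulo $q$, compatibly with the skeleta \cite{mnt}. One summand is
\begin{gather*}
 Y=\Sph^q\cup e^{2q}\cup\dots\cup e^{pq}.
\end{gather*}
Let $Y'$ be $Y$ without its top cell. The top cell is attached by the Hopf fibration followed by the projection $\CP^{k-1}\to Y'$. The map $\alpha_1:\Sph^q\to\Sph^1$ extends over $Y'$, since the obstructions lie in the groups $\pi^s_{jq-2}$ with $2\le j<p$, which have no $p$-torsion \cite{toda}.

Suppose that it extends over $Y$. The mapping cone then has one cell in each dimension $1+jq$, $0\le j\le p$. The Steenrod operation $P^1$ connects each cell to the next, because it detects $\alpha_1$ and because $P^1x^{j(p-1)}=-jx^{(j+1)(p-1)}$ in $H^*(\CP^k;\F_p)$. This contradicts the relation $(P^1)^p=0$.

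Hence the composition $\Sph^{2k-1}\to\CP^{k-1}\to Y'\to\Sph^1$ is a nonzero multiple of $\beta_1$. An integer multiple of the map $\CP^{k-1}\to\Sph^1$ is defined before localization and has composition exactly $\beta_1$.
\end{proof}

We write $\pi_c^*(X)$ for the reduced stable cohomotopy of the one-point compactification $X^+$. Let $\phi:X\to X'$ be a smooth map with a stable trivialization of $TX-\phi^*TX'$. The Pontryagin--Thom construction gives a pushforward $\phi_!$ on $\pi_c^*$ that lowers the degree by $\dim X-\dim X'$. It is compatible with compositions and with pullback along fiber bundles with compact fiber. For $X'$ a point we denote it by $\int_X$.

Let $T\subset G$ be the diagonal torus and $\Omega_T\subset M$ the set of matrices without zero rows. Then $\Omega_T/T=(\R\times\CP^{k-1})^r$. The external product of $r$ copies of the suspension of the map in Lemma~\ref{hopf} is a class
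\begin{gather}\label{torusclass}
 f\in\pi_c^{2r}(\Omega_T/T)\qquad\text{with}\qquad\int_{\Omega_T}f=\pm\beta_1^r .
\end{gather}
Here and below, a class on an orbit space is pulled back before it is integrated, and open subsets of vector spaces carry the constant framing.

\section{From the maximal torus to the unitary groups}\label{unitary}
\subsection{Matrices with orthogonal rows}
Divide $v\in M$ into blocks $v_1,\dots,v_l$, where $v_i$ has $r_i$ rows. The group $G$ acts freely on the open set $\Omega\subset\Omega_T$ where each $v_i$ has rank $r_i$.

\begin{lem}\label{transfer}
There is a class $f'\in\pi_c^{2r}(\Omega/G)$ with $\int_\Omega f'=\pm\,r_1!\cdots r_l!\,\beta_1^r$.
\end{lem}

\begin{proof}
Let $\mathfrak g$ and $\mathfrak t$ be the Lie algebras of $G$ and $T$. Consider the $T$-equivariant map
\begin{gather*}
 \mu:\Omega_T\to\mathfrak g/\mathfrak t,\qquad v\mapsto\sqrt{-1}\,(v_1v_1^*,\dots,v_lv_l^*)+\mathfrak t .
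\end{gather*}
Its zero set $O$ consists of the matrices whose rows are nonzero and are orthogonal within each block. Hence $O\subset\Omega$. The map $v_i\mapsto v_iv_i^*$ to the Hermitian matrices is a submersion at matrices of full rank, so $0$ is a regular value of $\mu$.

Regard $D=G\times_T\Omega_T$ as an open subset of $G/T\times M$ by $[g,v]\mapsto(gT,gv)$. Let $\tau$ be the pullback to $D$ of the tangent bundle of $G/T$. The map $\mu$ defines a $G$-invariant section of $\tau$ that is transverse to zero and has zero set $N=G\times_TO$. We obtain an equivariant isomorphism
\begin{gather}\label{framing}
 TN\oplus\tau\cong TD|_N=\tau\oplus(N\times M).
\end{gather}
The projection to $M$ is a map $N\to\Omega$ of free $G$-manifolds. Let $\phi:O/T\to\Omega/G$ be the induced map of orbit spaces. Dividing \eqref{framing} by $G$, and cancelling $\tau$ and the adjoint bundle, we get a stable trivialization of $T(O/T)-\phi^*T(\Omega/G)$. Since $O$ is closed in $\Omega_T$, we can define $f'=\phi_!(f|_{O/T})$.

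The principal bundle $N\to O/T$ is the pullback of $\Omega\to\Omega/G$. Therefore $\int_\Omega f'=\int_Nf$, where $N$ is framed by \eqref{framing}. In the second integral, $f$ is the restriction of a compactly supported class on $D$, namely the pullback along $D\to D/G=\Omega_T/T$.

Now forget the action. The zero set of any transverse section of $\tau$ is framed as in \eqref{framing}. A generic homotopy between two such sections gives a framed bordism that is closed in $D\times[0,1]$. Hence the integral of $f$ over the zero set is the same for all of them. Take the section given by a vector field on $G/T$ with nondegenerate zeros. A zero $gT$ contributes its index times the integral of $f\circ g^{-1}$ over $g\Omega_T$. As $G$ is connected, this integral is the one in \eqref{torusclass}. The indices add up to $\chi(G/T)=r_1!\cdots r_l!$.
\end{proof}

\subsection{Performance of the Main Construction}
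Let $\mathit{SF}$ denote the space of stable self-maps of spheres of degree one. We use the associated spaces $F/O$, $F/\mathit{PL}$, $\mathit{PL}/O$ and three standard facts (see \cite{hm}, \cite{mm}).
\begin{enumerate}
\item The group $\pi_i(F/\mathit{PL})$, $i>0$, is zero for odd $i$ and is $\Z$ or $\Z_2$ for even $i$.
\item For a compact smooth manifold $B_0$, each class in $[B_0/\partial B_0,\mathit{PL}/O]$ is realized by a new smoothing that is unchanged near the boundary. The image of the class in $[B_0/\partial B_0,F/O]$ is the normal invariant of the resulting homotopy equivalence.
\item Normal invariants are natural under pullback of smooth bundles with closed fibers. The normal invariant of a homotopy equivalence $\Sigma\to\Sph^n$ is $\pm[\Sigma]\in\coker J\subset\pi_n(F/O)$.
\end{enumerate}

We may replace $y$ by its $p$-component. The set of free orbits of $V$ is the manifold $B=\R^{d-2r}\times\Omega/G$. Regard $y$ as an element of $\pi_c^{-2r}(\R^{d-2r})$. For an integer $c$ put
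\begin{gather*}
 \gamma=c\cdot y\times f'\in\pi_c^0(B).
\end{gather*}
This class has $p$-power order. By Lemma~\ref{transfer}, its pullback along the collapse and quotient map $\Sph^V\to B^+$ is $\pm c\,r_1!\cdots r_l!\,\beta_1^ry$. The factorials are prime to $p$, so every multiple of $\beta_1^ry$ arises for some $c$.

The $\U(r_i)$-orbit of a matrix $v_i$ of full rank is determined by $v_i^*v_i$, that is, by an $r_i$-plane in $\C^k$ and a positive definite operator on it. Taking logarithms identifies $B$ with a vector bundle over a product of complex Grassmannians. Thus $B^+=B_0/\partial B_0$ for the disk bundle $B_0$, and all cells of $B^+$ other than the base point have the same parity. By (1) and the Atiyah--Hirzebruch spectral sequence, $[B^+,F/\mathit{PL}]$ has no $p$-torsion.

Since $d>2r$, the space $B^+$ is a suspension. Hence $1+\gamma\in[B^+,\mathit{SF}]$ has $p$-power order as well, and it vanishes in $[B^+,F/\mathit{PL}]$. Its image in $[B^+,F/O]$ therefore lifts to $\mathit{PL}/O$. By (2) we obtain a smooth manifold $B_0'$ and a smooth homotopy equivalence $h:B_0'\to B_0$ that is a diffeomorphism near the boundary and has normal invariant $1+\gamma$.

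Embed $B_0$ in $B$, and let $P\subset V$ be its preimage. This is a compact principal $G$-bundle over $B_0$. Set
\begin{gather*}
 \Sigma=(\Sph^V\setminus\operatorname{int}P)\cup_{\partial P}h^*P .
\end{gather*}
This is a closed smooth $G$-manifold of dimension $d-2r+2kr=d+rb$. The action is effective since it has free orbits. The bundle map $h^*P\to P$ and the identity on the complement form a homotopy equivalence $\Sigma\to\Sph^V$. By (3) its normal invariant is the pullback of $1+\gamma$ to $\Sph^V$. For a suitable $c$ we get $[\Sigma]=\beta_1^ry$. This completes the Main Construction and the proof of Theorem~\ref{large}.

\section{Flats and ordinary lines}\label{flats}
From now on $T$ is any torus and $V$ is a faithful real representation of $T$ of dimension $n$. A \emph{line} is a subspace of $\operatorname{Hom}(T,\Sph^1)\otimes\Q$ spanned by one nonzero weight of $V$. A \emph{flat} is a subspace spanned by lines, and its \emph{rank} is its dimension. A line $\ell\not\subset A$ is \emph{ordinary} over the flat $A$ if it is the only line of $A+\ell$ outside $A$. We call $V$ \emph{$R$-regular} if there is an ordinary line over every flat of rank at most $R$. The subtorus annihilated by $A$ is denoted by $K_A$.

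\begin{lem}\label{regular}
If $\rk T>R\lceil\log_2n\rceil$, the restriction of $V$ to some subtorus is $R$-regular.
\end{lem}

\begin{proof}
If a flat $A$ of rank at most $R$ has no ordinary line, replace $T$ by $K_A$. Each new line $(A+\ell)/A$ comes from at least two old ones. So the number of lines is at least halved, while the rank drops by at most $R$. After $\lceil\log_2n\rceil$ such steps we would have a faithful representation of a nontrivial torus without any lines.
\end{proof}

For a flat $B$ let $\Delta(B)$ be the following simplicial complex. Its faces are the sets $\sigma$ of lines such that $B+\sigma$ has rank $\rk B+|\sigma|$ and contains only the lines of $B$ and of $\sigma$. The link of $\sigma$ is $\Delta(B+\sigma)$.

\begin{lem}\label{connected}
If $V$ is $R$-regular, $j\ge-1$, and $2j+2\le R-\rk B$, then $\Delta(B)$ is $j$-connected.
\end{lem}

\begin{proof}
Given at most $2j+2$ vertices, let $A$ be the flat that they span together with $B$, and let $\ell$ be ordinary over $A$. Let $\sigma$ be a face on the given vertices. A line of $B+\sigma+\ell$ other than $\ell$ lies in $A\cap(B+\sigma+\ell)=B+\sigma$. Hence $\sigma\cup\{\ell\}$ is a face. So every subcomplex with at most $2j+2$ vertices lies in a closed star. By a theorem of Barmak \cite[Appendix]{farber}, a finite complex with this property is $j$-connected.
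\end{proof}

A \emph{pair} $(A,B)$ consists of flats $A\subset B$ with $\rk B\le\rk A+1$. We consider cochain complexes of the form
\begin{gather*}
 C^i=\bigoplus_{\rk A=i}C(A,B),\qquad
 d\,C(A,B)\subset\bigoplus_{A'\supset A}C(A',A'+B).
\end{gather*}
Such a complex is \emph{split} if the following holds for each pair $(A,B)$. For $\sigma\in\Delta(B)$ write $M(\sigma)=C(A+\sigma,B+\sigma)$. Then the components $M(\sigma)\to M(\sigma\cup\{\ell\})$ of $d$ are, up to the usual simplicial signs, maps $d_\ell$ with left inverses $\rho_\ell$, and any two of the maps $d_\ell,\rho_\ell$ with different subscripts commute.

\begin{lem}\label{exact}
If $V$ is $R$-regular and $C$ is split, then $H^i(C)=0$ for $2i+1\le R$.
\end{lem}

\begin{proof}
Assign to $(A,B)$ the two numbers $\rk A-\rk B$ and $\#\{\text{lines of }B\}-\rk B$, ordered lexicographically. No component of $d$ lowers this invariant. The components that preserve it are those from $(A,B)$ to $(A+\ell,B+\ell)$ with $\ell$ ordinary over $B$. We filter $C$ by the invariant and pass to the graded complex, where only these components remain.

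Call a line of $A$ removable from $(A,B)$ if it is not in the span of the other lines of $B$. Each pair is uniquely of the form $(A_0+\sigma,B_0+\sigma)$, where $(A_0,B_0)$ has no removable line and $\sigma\in\Delta(B_0)$. The graded complex is a direct sum over the pairs $(A_0,B_0)$. Fix one of them. The commuting idempotents $d_\ell\rho_\ell$ give decompositions
\begin{gather*}
 M(\sigma)\cong\bigoplus_{\tau\subset\sigma}L(\tau),\qquad L(\tau)=\bigcap_{\ell\in\tau}\ker\rho_\ell\subset M(\tau),
\end{gather*}
under which the $d_\ell$ are the inclusions. For fixed $\tau$ the copies of $L(\tau)$ form the reduced cochain complex of $\Delta(B_0+\tau)$. With $a=\rk(A_0+\tau)$, its degree $j$ lies in degree $i=a+j+1$ of $C$. Since
\begin{gather*}
 2j+2+\rk(B_0+\tau)\le2(i-a)+a+1\le2i+1,
\end{gather*}
the claim follows from Lemma~\ref{connected}.
\end{proof}

\section{The orbit filtration of a representation sphere}\label{orbits}
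Fix a prime $p$, which may now be $2$. All spectra are localized at $p$. For $X=\Sph^U$ let $X_i$ be the union of the orbits of dimension at most $i$, and let $X_{-1}$ be the base point $\infty$.

We use repeatedly the following consequence of the long exact sequences. Suppose that a cohomology theory is an iterated extension of $m$ theories, and that each of $m$ composable maps induces zero in all of these. Then the composition induces zero in the given theory.

Let $I$ be the fiber of the unit $\Sph\to\MU$ and let $\Sph_m$ be the cofiber of $I^{\wedge m}\to\Sph$. A class has Adams--Novikov filtration at least $m$ if it vanishes in $\pi_*\Sph_m$. The spectrum $\Sph_m$ is an iterated extension of the $m$ spectra $\MU\wedge I^{\wedge j}$, $0\le j<m$. Each of them is a wedge of finite type, and hence a product, of suspensions of $\MU$.

\subsection{Borel cohomology}
We first record a version of the Atiyah--Bredon exact sequence \cite{bredon74} for representation spheres.

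\begin{lem}\label{borel}
For $i\ge-1$ the map $X/X_i\to X/X_{i+1}$ induces zero in reduced Borel $\MU$-cohomology and $\KU$-cohomology.
\end{lem}

\begin{proof}
We show that the cohomology of $X/X_i$ lies in degrees congruent to $\dim U+i+1$ modulo $2$. We allow $T$ to be any compact abelian Lie group and $U$ to be a sum of a trivial and a complex representation. Write $X/X_i=\Omega_i(U)^+$.

For $i=-1$ the claim follows from the Thom isomorphism, since $\MU^*(BT)$ and $\KU^*(BT)$ lie in even degrees \cite{landweber}, \cite{as}. Let $i\ge0$. If $U$ is trivial, then $\Omega_i(U)$ is empty. Otherwise write $U=U'\oplus\C_\chi$ and use induction on the dimension. If $\chi$ has finite order, then $\Omega_i(U)=\Omega_i(U')\times\C_\chi$ and the Thom isomorphism applies. If not, put $K=\ker\chi$. Then $\Omega_i(U)$ has the closed subset $\Omega_i(U')$ with complement $\R\times T\times_K\Omega_{i-1}(U'|_K)$. Both parts have cohomology of the required parity.
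\end{proof}

\subsection{Coefficient systems}
A closed subgroup $P\subset T$ is $p$-toral if $\pi_0P$ is a $p$-group. Every closed subgroup $K$ has a largest $p$-toral subgroup $K_p$. By a \emph{system} we mean a presheaf, in the homotopy coherent sense, on the topological category of the orbits $T/P$ with $P$ $p$-toral. A $T$-space $X$ gives the system $T/P\mapsto X^P$. For a system $\bE$ of spectra and a pointed $T$-space $X$, let $\bE(X)$ be the spectrum of maps of systems from $\Sigma^\infty X$ to $\bE$. This is an equivariant cohomology theory. On orbits we have
\begin{gather}\label{cell}
 \bE(T/K_+)\simeq\bE(T/K_p)^{h(K/K_p)}\simeq\bE(T/K_p),
\end{gather}
because $K/K_p$ has order prime to $p$ and acts through the connected group $T/K_p$. In particular, if a subtorus fixes $X$, then $\bE(X)$ involves only the groups $P$ containing it. Evaluation on the free orbit gives a map to the Borel theory
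\begin{gather*}
 \bE^b(X)=F(X,\bE(T/1))^{hT}.
\end{gather*}

Let $U$ be a positive multiple of $V$ and $X=\Sph^U$. Let $U_A^\circ$ be the set of vectors whose stabilizer has identity component $K_A$. Then
\begin{gather*}
 X_i/X_{i-1}=\bigvee_{\rk A=i}(U_A^\circ)^+ .
\end{gather*}
The groups $\pi_*\bE(X_i/X_{i-1})$ form a cochain complex, the first page of the spectral sequence of the filtration. So do the groups $H_*(\bE(X_i/X_{i-1});\F_p)$. The differential has components from $A$ to $A'$ only for $A\subset A'$.

Let $U[\ell]$ be the sum of the weight spaces of the nonzero weights on $\ell$, and let $S(U[\ell])$ be its unit sphere. For $\sigma\in\Delta(A)$ we have
\begin{gather}\label{product}
 (U_{A+\sigma}^\circ)^+=\Sph^{|\sigma|}\wedge(U_A^\circ)^+\wedge\bigwedge_{\ell\in\sigma}S(U[\ell])_+ .
\end{gather}
Up to simplicial signs, the component of the differential that adds $\ell$ is the pullback along $S(U[\ell])_+\to\Sph^0$.

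\subsection{Vector bundles}
Let $\bO$ be the system of groups
\begin{gather*}
 T/P\mapsto\operatorname{colim}_N\mathrm O(NV)^P,
\end{gather*}
where $P$ acts by conjugation, and let $\bSO$ consist of the identity components. The space $B\bSO(T/P)$ is a product of copies of $B\mathrm{SO}$ and $B\U$, one for each irreducible real representation of $P$ that occurs in $V$. The Whitney sum makes its $p$-localization the infinite loop space of a system $\bk$ of $1$-connected spectra.

\begin{lem}\label{bundles}
Let $V$ be $R$-regular, $Z=\Sph^V$, and $2s+1\le R$. Then the restriction $\pi_*\bk(Z)\to\pi_*\bk(Z_s)$ is zero.
\end{lem}

\begin{proof}
On the orbits fixed by $K_A$, vector bundles split naturally into $K_A$-isotypical parts, and so does $\bk$. We group these parts into summands $\bk_{A,B}$, one for each pair $(A,B)$. The summand $\bk_{A,A}$ belongs to the weights in $A$, including zero. For $B\ne A$ the summand $\bk_{A,B}$ belongs to the weights in $B\setminus A$. On orbits fixed by $K_A$, and for $A'\supset A$, the summand $\bk_{A,B}$ is part of $\bk_{A',A'+B}$. Hence the groups $C(A,B)=\pi_*\bk_{A,B}((V_A^\circ)^+)$ form a complex as in section~\ref{flats}. By Lemma~\ref{exact} it suffices to show that this complex is split.

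On each line $\ell$ choose a weight $\chi$ such that all weights on $\ell$ lie in $\Z_{(p)}\chi$. A unit weight vector gives an orbit $T/\ker\chi\subset S(V[\ell])$. Let $\ell$ be ordinary over $B$, and let $Q$ be a finite pointed $T$-complex fixed by $K_A$. We claim that the pullback
\begin{gather}\label{pullback}
 \bk_{A,B}(Q)\to\bk_{A+\ell,B+\ell}\bigl(Q\wedge(T/\ker\chi)_+\bigr)
\end{gather}
is an equivalence. It is enough to consider $Q=T/K_+$ with $K\supset K_A\supset K_B$. The character $\chi$ is surjective on $K_B$. Hence $T/K\times T/\ker\chi$ is a single orbit, and $P'=(K\cap\ker\chi)_p$ maps onto $K_p/K_B$. So the weights in $B$ give the same irreducible representations, with the same endomorphisms, for $P'$ as for $K_p$. The only further weights in $B+\ell$ lie on $\ell$. They play no role if $B\ne A$, and they are trivial on $P'$ by the choice of $\chi$. In case $V^T=0$ we include the trivial representation in the definition of $\bk$; in the application $V^T\ne0$. The claim now follows from \eqref{cell}.

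In view of \eqref{product}, we define $\rho_\ell$ as restriction to the chosen orbit in $S(V[\ell])$ followed by the inverse of \eqref{pullback}. The commutation rules hold by naturality.
\end{proof}

\subsection{Cohomotopy}
Let $N\ge n$, $W=NV$, $U=V\oplus W$, and $X=\Sph^U$. Let $\bS$ be the system $T/P\mapsto\Sigma^\infty(\Sph^W)^P$. By \eqref{cell} the spectra $Y_i=\bS(X_i)$ are finite.

\begin{lem}\label{parity}
Let $V$ be $R$-regular and $2i+1\le R$. For $j\le0$ the group $H_j(Y_i;\F_p)$ vanishes unless $j\equiv n+i$ modulo $2$.
\end{lem}

\begin{proof}
Put $G_A=\bS((U_A^\circ)^+)$. We first prove the same statement for $G_A$ with $\rk A=i$. Stratify $U_A^\circ$ by the sets $U_P$ of vectors whose stabilizer $K$ has $K_p=P$. By \eqref{cell}, $\bS(U_P^+)$ is the Borel $T/P$-cohomology of $U_P^+$ with coefficients in $\Sph^{W^P}$. The torus $T/P$ has rank $i$ and acts on $U_P$ with finite stabilizers of order prime to $p$. So $U_P/T$ is an oriented $\F_p$-homology manifold. The Thom isomorphism and Poincar\'e duality give
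\begin{gather*}
 H_j(\bS(U_P^+);\F_p)\cong H_c^{\dim W^P-j}(U_P/T;\F_p)\cong H_{j+\dim V^P-i}(U_P/T;\F_p).
\end{gather*}
If $U_P$ is nonempty, it is the complement in $U^P$ of finitely many subspaces of codimension at least $2N+2$. It is thus $2N$-connected, and for $j\le0$ the last group is a homology group of $B(T/P)$. Since $\dim V^P\equiv n$ modulo $2$, it vanishes unless $j\equiv n+i$.

Next we show that the complex with $C(A,A)=H_*(G_A;\F_p)$, and $C(A,B)=0$ for $B\ne A$, is split. Let $D_\ell$ be the value on $S(U[\ell])_+$ of the system of $\Sph^{W[\ell]}$. By \eqref{product} the smash product defines maps
\begin{gather*}
 G_A\wedge\bigwedge_{\ell\in\sigma}D_\ell\longrightarrow\Sigma^{|\sigma|}G_{A+\sigma},\qquad\sigma\in\Delta(A).
\end{gather*}
These are equivalences. Indeed, $T$ maps onto $T/K_A\times\prod_\ell T/K_\ell$. A product of orbits, one from each factor in \eqref{product}, is therefore a single orbit. The subspace of $W$ fixed by the $p$-toral part of its stabilizer is the direct sum of the corresponding subspaces of $W^{K_A}$ and of the $W[\ell]$. So the claim follows from \eqref{cell} by induction over the cells.

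Under these equivalences, $d_\ell$ is the product with the class $e_\ell\in H_0(D_\ell;\F_p)$ of the zero section. We check that $e_\ell\ne0$. Let $\chi$ be a nonzero weight on $\ell$ of greatest $p$-adic valuation, $P=(\ker\chi)_p$, and $2a=\dim V[\ell]^P$. On $S(U[\ell]^P)$ the class $e_\ell$ restricts to the Euler class of $W[\ell]^P$ in
\begin{gather*}
 H^*_{T/P}\bigl(S(U[\ell]^P);\F_p\bigr)=\F_p[x]/x^{(N+1)a}.
\end{gather*}
All weights of the circle $T/P$ on this space are prime to $p$, so the Euler class is a nonzero multiple of $x^{Na}$. Linear forms with value $1$ on the $e_\ell$ now provide the maps $\rho_\ell$.

By Lemma~\ref{exact}, the second page of the homology spectral sequence of the tower $Y_i\to\dots\to Y_0$ is concentrated in column $i$. Hence $H_*(Y_i;\F_p)$ is a quotient of $\bigoplus_{\rk A=i}H_*(G_A;\F_p)$.
\end{proof}

\begin{lem}\label{high}
Let $m\ge1$ and let $V$ be $(4m-1)$-regular. Suppose that the restriction of $u\in\pi_0\bS^b(X)$ to $X_{2m-1}$ comes from $\pi_0Y_{2m-1}$. Then the underlying stable map $\Sph^U\to\Sph^W$ has Adams--Novikov filtration at least $m$.
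\end{lem}

\begin{proof}
Give the $Y_i$ minimal cell structures and make the maps $Y_i\to Y_{i-1}$ cellular. By Lemma~\ref{parity}, for $i\le2m-1$ the cells of the $0$-skeleton $Y_i^{(0)}$ all have the parity of $n+i$. So $\MU\wedge Y_{i-1}^{(0)}$ has homotopy only in the parity opposite to the cells of $Y_i^{(0)}$, and the map $Y_i^{(0)}\to\MU\wedge Y_{i-1}^{(0)}$ is null. Hence $Y_i^{(0)}\to Y_{i-1}^{(0)}$ induces zero in every theory represented by an $\MU$-module.

The spectrum $F(X_{m-1},\Sph^W\wedge\Sph_m)^{hT}$ is an iterated extension of $m$ such modules. The image of $u$ in it factors through the $m$ maps
\begin{gather*}
 Y_{2m-1}^{(0)}\to\dots\to Y_{m-1}^{(0)}
\end{gather*}
and therefore vanishes. So with coefficients in $\Sph^W\wedge\Sph_m$ the class $u$ is pulled back from $X/X_{m-1}$ along the $m$ maps
\begin{gather*}
 X=X/X_{-1}\to X/X_0\to\dots\to X/X_{m-1}.
\end{gather*}
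By Lemma~\ref{borel} and the Thom isomorphism for $W$, this pullback is zero. In particular, the underlying class vanishes in $\pi_n\Sph_m$.
\end{proof}

\section{Proof of Theorem~\ref{estimate}}\label{proofest}
\subsection{The linear model}
Let $T$ be the given torus. We may assume $m\ge1$. We use Smith theory and the Borel formula (see \cite{borel}). The fixed set of a nontrivial torus acting effectively on $\Sigma$ is a homology sphere, possibly empty, and some subtorus of corank one has a fixed set whose dimension is larger by at least two. After lowering the rank by two, we can thus assume $\dim\Sigma^T\ge3$. Let $V$ be the tangent representation at a fixed point $x_0$. By Lemma~\ref{regular} we can shrink $T$ further so that $V$ is $(4m+5)$-regular. The sphere $Z=\Sph^V$ and the subspaces $Z_i$ are triple suspensions.

The classes of the framings of $\Sigma$ form a coset of the image of $J$ in the finite group $\pi_n^s$, and the filtration is determined prime by prime. It therefore suffices to find, for each $p$, an element of filtration at least $m$ in the $p$-component of this coset.

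Choose an invariant metric and a small radius. For $x\in\Sigma$ let $c_x:\Sigma\to\Sph^{T_x\Sigma}$ collapse the complement of the ball about $x$. This family of maps is continuous and equivariant. For $p$-toral $P$ the fixed set $\Sigma^P$ is a connected $\Z_{(p)}$-homology sphere. So for $x\in\Sigma^P$ the map $c_x$ is a $\Z_{(p)}$-homology equivalence on $P$-fixed sets, and $T_x\Sigma\cong V$ as representations of $P$.

We compose $c_{x_0}$ with the inversion of $\Sph^V$ to get a pointed map $\Sigma\to Z$. It induces an equivalence on spaces of maps into any system of $p$-local nilpotent spaces.

\subsection{The normal invariant}
The frame bundle with fibers $\operatorname{Isom}(V,T_x\Sigma)$ is a principal $\mathrm O(V)^P$-bundle on $P$-fixed sets. It is classified by a pointed map of systems $\Sigma\to B\bO$. This map lifts to $B\bSO$. For odd $p$ the group $\pi_0\bO(T/P)$ is detected by the determinant, and an orientation of $\Sigma$ gives the lift. For $p=2$ the obstruction is a map to the system $B\pi_0\bO$ of $2$-local spaces. It factors through the triple suspension $Z$ and is hence null.

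Let $\bSF(T/P)$ be the colimit over $N$ of the identity components of the monoids of $p$-local stable self-maps of the system of $\Sph^{NV}$ over $T/P$. At stage $N$ this is a component of $\Omega^\infty\bS(T/P_+\wedge\Sph^W)$ with $W=NV$. Compactification defines $J:B\bSO\to B\bSF$. Let $\hat c_x$ be the unreduced suspension of $c_x$, pointed by one of the poles. The stable equivalences
\begin{gather}\label{triv}
 \hat c_{x_0}\circ\hat c_x^{-1}:\Sph^{T_x\Sigma\oplus\R}\to\Sph^{V\oplus\R}
\end{gather}
form a null-homotopy of $\Sigma\to B\bSF$. They lie in the identity components because this holds at $x_0$ and all $\Sigma^P$ are connected. Passing from $\Sigma$ to $Z$ we obtain a class $\xi\in\pi_0\bk(Z)$ together with a null-homotopy of $J\xi$.

Forget the action for a moment. A stable framing $\varphi$ of $\Sigma$ gives a second null-homotopy. Its difference from \eqref{triv} is a map $\Sigma\to\mathit{SF}$, that is, an element of $\pi_n^s$. We claim that this element is $\pm[\Sigma,\varphi]$. The maps $\varphi_x\circ c_x$ form the duality pairing $\Sigma_+\wedge\Sigma_+\to\Sph^n$. The fundamental class pairs to $1\in\pi^0(\Sigma)$, and the point $x_0$ pairs to the collapse map $\delta\in\pi^n(\Sigma)$. Passing to the unreduced suspension amounts to restricting the pairing to the fiber $\iota:\Sph^n\to\Sigma_+$ of $\Sigma_+\to\Sph^0$. The fundamental class is $\iota+[\Sigma,\varphi]\,x_0$. Hence $\iota$ pairs to $1\pm[\Sigma,\varphi]\,\delta$, as claimed.

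A $p$-local null-homotopy of the stable tangent bundle differs from $\varphi$ by an element of $\pi_n(\mathrm{SO})_{(p)}$. Up to sign, it therefore also yields an element of the $p$-component of our coset.

\subsection{The choice of the framing}
By Lemma~\ref{bundles} with $s=2m+2$ there is a null-homotopy $H$ of $\xi$ on $Z_{2m+2}$. The summand of $\bk(T/T)$ that belongs to the trivial representation maps by an equivalence to $\bk(T/1)$. So $T$ acts trivially on the latter spectrum. On Borel constructions, $\xi$ and $H$ thus define a class in
\begin{gather*}
 \bigl[(Z/Z_{2m+2})_{hT},B\mathrm{SO}_{(p)}\bigr]=\widetilde{\KO}{}^0\bigl((Z/Z_{2m+2})_{hT}\bigr).
\end{gather*}
Since $\eta^3=0$ in $\KO$ and $\KO/\eta\simeq\KU$, the spectrum $\KO$ is a retract of an iterated extension of three suspensions of $\KU$. By Lemma~\ref{borel} our class vanishes on $(Z/Z_{2m-1})_{hT}$. In other words, the Borel image of $\xi$ has a null-homotopy $H'$ on all of $Z$ that agrees with $H$ on $Z_{2m-1}$.

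Compare $JH$ and $JH'$ with the null-homotopy \eqref{triv}, and subtract the identity. For large $N$ we obtain classes
\begin{gather*}
 w\in\pi_0\bS(Z_{2m-1}\wedge\Sph^W)\qquad\text{and}\qquad u\in\pi_0\bS^b(Z\wedge\Sph^W)
\end{gather*}
such that $u$ restricts to the Borel image of $w$. A finite $N$ suffices for $w$ by \eqref{cell}, since $Z_{2m-1}$ is a finite complex. On the Borel theories the stabilization maps are equivalences.

Now $X=Z\wedge\Sph^W$, and $X_{2m-1}$ is contained in $Z_{2m-1}\wedge\Sph^W$. By Lemma~\ref{high} the underlying class of $u$ has filtration at least $m$. By the previous subsection it lies, up to sign, in the $p$-component of the coset $[\Sigma]$. This proves Theorem~\ref{estimate}. \qed

\end{document}
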